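\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\cN{\mathcal N}
\def\cL{\mathcal L}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\sF{\mathsf F}
\def\Loc{\operatorname{Loc}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\allowdisplaybreaks

\title{Global Well-Posedness of Polynomial Stochastic Quantization Equations on Rough Spaces in the Full Subcritical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $M$ be a compact metric measure space with sub-Gaussian heat kernel bounds and spectral dimension $d_s$. For every odd $n\ge3$ we solve the $\Phi^{n+1}$ equation on $M$ pathwise and globally in time whenever $d_s<2(n+1)/(n-1)$. This is the whole subcritical range, and the H\"older exponent of the heat kernel plays no role. The renormalized approximations converge almost surely and the limit comes down from infinity. It has a unique stationary law, whose one-time marginal is a non-Gaussian limit of regularized Gibbs measures. The solution also depends continuously on the heat kernel. In particular we obtain well-posedness and homogenization for $\Phi^4_3$ with bounded measurable coefficients. Taylor expansion, which is unavailable on fractals, is replaced by a cancellation that comes from reversibility and uses only the Dirichlet energy.
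\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\ge3$ be odd. We study the $\Phi^{n+1}$ equation
\begin{equation}\label{eq:formal}
\partial_tu=-Lu-u-u^n+\xi,
\end{equation}
where $-L$ generates a symmetric diffusion on a compact metric measure space $M$ and $\xi$ is space-time white noise. It is the Langevin dynamics of a Euclidean field theory \cite{PW81}. If the heat kernel behaves like $t^{-d_s/2}$ on the diagonal and $d_s\ge2$, solutions are distributions and the equation must be renormalized. Power counting predicts that finitely many divergences occur exactly when
\begin{equation}\label{eq:sub}
d_s<\frac{2(n+1)}{n-1}.
\end{equation}
On fractals $d_s$ need not be an integer, so these spaces realize, with a local operator, the intermediate dimensions of the physics literature.

For smooth geometry the subcritical regime is well understood. After the work of Da Prato and Debussche \cite{DPD}, local solution theories were built from regularity structures \cite{Hai14,BCCH}, paracontrolled calculus \cite{GIP} and the renormalization group \cite{Kup,Duch}. Global bounds for the cubic equation in the whole subcritical range are in \cite{CMW,DGR}. These theories have been carried to manifolds \cite{HS23} and, in part, to spaces with Gaussian heat kernel and gradient bounds \cite{BB16}. Beyond the first few orders they rely on Taylor expansion.

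The closest work to ours is that of Chen and Yang \cite{CY}, who began the study of \eqref{eq:formal} on spaces with Hausdorff dimension $d_h$, walk dimension $d_w$ and sub-Gaussian heat kernel bounds. Here $d_s=2d_h/d_w$. Using the Da Prato--Debussche method they obtain local solutions when
\begin{equation}\label{eq:CY}
n<\frac12\,\frac{d_h+d_w}{d_h-d_w}\qquad\text{and}\qquad n<\frac{2\Theta}{d_h-d_w}+1,
\end{equation}
where $\Theta$ is the H\"older exponent of the heat kernel. If also $n<d_w/(d_h-d_w)$, they obtain global solutions and an invariant measure. They ask whether the gap between local and global theory can be closed, and whether the invariant measure is unique and non-Gaussian. They also point out that a theory of higher order needs new ideas, since such spaces have no polynomials. For $d_s<2$, where no renormalization occurs, a microscopic derivation of the equation on the gasket is given in \cite{CSY}.

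We prove global well-posedness and unique ergodicity in the whole range \eqref{eq:sub}. For $d_h>d_w$ this range reads $n<(d_h+d_w)/(d_h-d_w)$.

The difficulty is the following. Each divergent subdiagram is a multilinear form concentrated at a small time scale $\sigma$. It must be replaced by a local counterterm when it acts on functions that vary at a larger scale $\tau$. Near the threshold \eqref{eq:sub} the replacement has to gain almost a full factor $\sigma/\tau$, which is two spatial derivatives in $\R^d$. H\"older continuity gains only $(\sigma/\tau)^{\Theta/d_w}$. We observe that, after integration over time, every divergent form is symmetric in \emph{all} its arguments, including the output. All terms that are linear in spatial increments then cancel. The quadratic terms are controlled by the Dirichlet energy, which gains exactly $\sigma/\tau$ on every space. This works for any number of arguments. That matters for $n\ge5$, where the coefficients of $u^3,\dots,u^{n-2}$ need corrections of arbitrarily high order.

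Several ingredients are borrowed. The effective force and the equation for its remainder are Duch's \cite{Duch}. We bound moments by Polchinski's induction \cite{Pol}, applied to the response functional of \cite{MSR}. The identity behind the symmetry is the diagrammatic form of Parisi--Wu equivalence \cite{PW81,GH83}, which we need with a scale cutoff. That large solutions see small noise after rescaling is the principle behind \cite{CMW,CG25}. Shifting the noise to prove uniqueness follows \cite{HM18}, and tilting the measure to bound its tails follows \cite{HSt}.

\subsection{Assumptions and Main Results}

\begin{assumption}\label{A}
The space $(M,d)$ is compact, and $\mu(B(x,r))\asymp r^{d_h}$ for $0<r\le\operatorname{diam}M$. The operator $L\ge0$ is self-adjoint on $L^2(\mu)$, and $P_t=e^{-tL}$ is a Markov semigroup with $P_t1=1$ and a continuous kernel $p_t$. For some $d_w\ge2$, and with different constants $c$ on the two sides,
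\[
p_t(x,y)\asymp t^{-d_h/d_w}\exp\Big(-c\big(d(x,y)^{d_w}/t\big)^{1/(d_w-1)}\Big),\qquad 0<t\le1 .
\]
\end{assumption}

Throughout, Assumption \ref{A} and \eqref{eq:sub} hold. We write $\norm\cdot$ for the supremum norm and $\cL=\partial_t+L+1$. A function $f$ on $\R\times M$ is \emph{smooth} if all $\partial_t^jL^{j'}f$ are bounded and continuous. It is a \emph{test function} if it is also compactly supported in time. The smooth functions of $x$ alone form the space $\mathcal S$.

For $\eps\in\{2^{-j}:j\ge1\}$ we regularize \eqref{eq:formal} by
\begin{equation}\label{eq:reg}
\cL u_\eps=P_\eps F_\eps(u_\eps)+P_{\eps/2}\xi,\qquad F_\eps(u)=-u^n+\sum_{b=1,3,\dots,n-2}c_{\eps,b}(x)\,u^b .
\end{equation}
Equivalently, $u_\eps=P_{\eps/2}\phi$, where $\phi$ follows the Langevin dynamics of a potential evaluated at $P_{\eps/2}\phi$.

\begin{theorem}[Global well-posedness]\label{thm:main}
There are deterministic bounded functions $c_{\eps,b}$, continuous stationary adapted fields $\Phi_\eps$, and $\kappa>0$, such that the following hold almost surely.
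\begin{enumerate}
\item[(i)] For every test function $f$, $\Phi_\eps(f)$ converges to a limit $\Phi(f)$.
\item[(ii)] Let $s<s'$ and $v\in C(M)$. For all small $\eps$, the solution of \eqref{eq:reg} with $u_\eps(s)=\Phi_\eps(s)+v$ exists on $[s,s']$. The function $u_\eps(t)-\Phi_\eps(t)$ converges to a limit $S_{s,t}v$ at rate $\eps^\kappa$, uniformly on $[s,s']\times M$ and for $v$ in bounded sets.
\item[(iii)] The maps $S_{s,t}$ form a locally Lipschitz flow on $C(M)$, and
\[
\sup_{v\in C(M)}\norm{S_{s,t}v}\le C(t-s)^{-1/(n-1)}+\Xi_t,
\]
where every moment of $\Xi_t$ is bounded uniformly in $t$.
\end{enumerate}
\end{theorem}

We call $u=\Phi+S_{s,\cdot}v$ the solution of \eqref{eq:formal} started from $v$. The field $\Phi_\eps$ is an explicit polynomial in the noise, and it plays the part of the linear solution in \cite{CY}.

A \emph{stationary solution} is a jointly stationary pair $(\xi,w)$ such that $w(t)=S_{s,t}w(s)$ for all $s\le t$, and the noise after time $t$ is independent of $(\xi,w)$ before $t$. We then put $u=\Phi+w$.

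To define Gibbs measures we cut off very large fields. Let $\cN_\eps=\eps^{-\zeta}$, with $\zeta>0$ fixed in Section \ref{sec:prelim}. Put $\hat F_\eps(y)=F_\eps(y)$ for $|y|\le\cN_\eps$ and $\hat F_\eps(y)=yF_\eps(\cN_\eps)/\cN_\eps$ otherwise. Let $\hat U_\eps(y)=\int_0^y\hat F_\eps$. Let $\nu_\eps$ be the law of $P_{\eps/2}\phi$ under the probability measure proportional to
\begin{equation}\label{eq:gibbs}
\exp\Big(2\int_M\hat U_\eps(P_{\eps/2}\phi)\,d\mu\Big)\,\nu_{\rm free}(d\phi),
\end{equation}
where $\nu_{\rm free}$ is the centred Gaussian measure with covariance $\frac12(L+1)^{-1}$.

\begin{theorem}[Invariant measure]\label{thm:inv}\leavevmode
\begin{enumerate}
\item[(i)] Stationary solutions exist, and $u$ has the same law for all of them. Let $g$ be a bounded continuous function of finitely many pairings $u(f)$. Along the solution started from any $v\in C(M)$, the time averages of $g$ converge almost surely to its stationary mean.
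\item[(ii)] The stationary $u$ is reversible, and $t\mapsto u(t,h)$ has a continuous version for each $h\in\mathcal S$. The finite-dimensional distributions of $\nu_\eps$ converge to those of the law $\nu$ of $u(0,\cdot)$.
\item[(iii)] For $h\in\mathcal S\setminus\{0\}$ the variable $u(h)$ is non-constant under $\nu$, and $\int e^{ru(h)}d\nu\le C_he^{C_h|r|^{1+1/n}}$ for all $r\in\R$. In particular it is not Gaussian.
\end{enumerate}
\end{theorem}

\begin{theorem}[Dependence on the operator]\label{thm:stab}
Let $L_j$ and $L$ satisfy Assumption \ref{A} on the same space with the same constants. Suppose $p^j_t\to p_t$ uniformly for each $t>0$, and drive all equations by the same noise. Then $S^j_{0,t}v\to S_{0,t}v$ in probability, locally uniformly in $(t,x)$, for every $v\in C(M)$. Moreover $\Phi^j(\psi\otimes P^j_sh)\to\Phi(\psi\otimes P_sh)$ in probability for $\psi\in C_c^\infty(\R)$, $s>0$ and $h\in C(M)$.
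\end{theorem}

\subsection{Interpretations and examples}

\textit{Fractals.} The product of two Sierpi\'nski gaskets has $d_s\approx2.73$. Condition \eqref{eq:CY} excludes $\Phi^4$ there, while \eqref{eq:sub} allows both $\Phi^4$ and $\Phi^6$. On the product of two Vicsek sets, \eqref{eq:CY} gives $n\le5$ and \eqref{eq:sub} gives $n\le11$. The product of three Vicsek sets has $d_s\approx3.57$ and carries $\Phi^4$. Every generalized Sierpi\'nski carpet in $\R^3$ satisfies Assumption \ref{A} \cite{BaB} and has $d_s\le d_h<3$. So it carries $\Phi^4$ and $\Phi^6$, whatever its unknown exponents $d_w$ and $\Theta$ are.

\medskip\noindent\textit{Measurable coefficients.} Let $L=-\nabla\cdot a\nabla$ on $\mathbb T^3$, with $a$ symmetric, bounded, measurable and uniformly elliptic. Assumption \ref{A} is then Aronson's estimate \cite{Aro}. If $a_j\to a$ in the sense of $G$-convergence, with common ellipticity constants, the semigroups converge strongly in $L^2$ \cite{JKO}. By Nash's continuity estimate the kernels converge uniformly. This proves the following.

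\begin{corollary}
The renormalized $\Phi^4_3$ equation is globally well posed for every such $a$. Its solution is continuous under $G$-convergence, in the sense of Theorem \ref{thm:stab}.
\end{corollary}

This covers both periodic and stationary ergodic homogenization. Periodic homogenization of $\Phi^4_3$ with more regular coefficients is studied in \cite{HS25}.

\medskip\noindent\textit{Future directions.} We treat the regularization \eqref{eq:reg} and one explicit choice of counterterms. We do not compare different schemes. In particular we do not compare ours with that of \cite{CY}, whose approximations are not gradient systems. We obtain no rate of mixing, and we say nothing about equality in \eqref{eq:sub}.

\subsection{Paper Organization}

Section \ref{sec:prelim} fixes a scale decomposition and a way of measuring multilinear forms. Section \ref{sec:loc} contains the substitute for Taylor expansion. Section \ref{sec:ren} constructs the counterterms and bounds the stochastic objects. Theorems \ref{thm:main} and \ref{thm:stab} are proved in Section \ref{sec:sol}, and Theorem \ref{thm:inv} in Section \ref{sec:inv}. Two elementary proofs are left to the Appendix.

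\section{Preliminaries}\label{sec:prelim}

Assumption \ref{A} implies, for all $j,A\ge0$ and $t>0$,
\begin{equation}\label{eq:hk}
|L^jp_t(x,y)|\lesssim t^{-j}(t\wedge1)^{-d_s/2}\big(1+d(x,y)/t^{1/d_w}\big)^{-A}.
\end{equation}
For $t\le1$ this is Davies' bound on time derivatives (\cite[Theorem 4]{Dav}; see also \cite[Section 2]{CY}). For $t\ge1$ it follows from the spectral theorem. Hence $L^jP_t$ has norm $\lesssim t^{-j}$ on $L^1$ and on $L^\infty$.

We have $\iint p_t(x,y)|f(x)-f(y)|^2\le2t\langle f,Lf\rangle$. Combined with the lower heat kernel bound at $t=r^{d_w}\wedge1$, this gives
\begin{equation}\label{eq:energy}
\iint_{d(x,y)\le r}|f(x)-f(y)|^2\,d\mu\,d\mu\lesssim r^{d_h+d_w}\langle f,Lf\rangle,\qquad r>0 .
\end{equation}

By \eqref{eq:sub} we can fix irrational numbers
\[
\max\Big(0,\frac{d_s-2}4\Big)<\beta<\alpha<\zeta<\frac1{n-1}.
\]
Put $\delta=1-(n-1)\alpha$, $\delta'=1-(n-1)\beta$ and $D=1+d_s/2$. Thus $0<\delta<\delta'$ and $D<2+2\beta$. Fix an integer $i_*$ with $i_*\delta\ge2+\alpha$.

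The letters $\sigma,\tau\in(0,1]$ denote time scales. For points $z=(t,x)$ and $z'=(t',x')$, and for a tuple $\mathbf z=(z_1,\dots,z_k)$, let
\[
\varrho_\tau(z,z')=1+\frac{|t-t'|}\tau+\frac{d(x,x')}{\tau^{1/d_w}},\qquad\varrho_\tau(\mathbf z)=\max_{j,j'}\varrho_\tau(z_j,z_{j'}).
\]
Then $\int\varrho_\tau(z,z')^{-A}dz'\lesssim\tau^D$ for large $A$.

\subsection{Scale decomposition}

Let $G_\eps(t)=1_{t>0}\,e^{-t}P_{t+\eps}$, acting by convolution in time. The stationary solution $X_\eps$ of $\cL X_\eps=P_{\eps/2}\xi$ has covariance $C_\eps(t)=\frac12\int_{|t|}^\infty G_\eps(s)\,ds$. The covariance of $X_\eps$ with $X_{\eps'}$ is $C_{(\eps+\eps')/2}$. We often drop the index $\eps$.

Fix a smooth non-increasing $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Set
\begin{equation}\label{eq:fdt}
G^{\le\tau}(t)=\chi(t/\tau)G(t),\qquad C^{\le\tau}(t)=\frac12\int_{|t|}^\infty G^{\le\tau}(s)\,ds .
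\end{equation}
Thus the relation between $G$ and $C$ is kept at every scale. We do not need $C^{\le\tau}$ to be positive definite. Write $G^{>\tau}$ and $C^{>\tau}$ for the complementary parts, and $\dot G_\tau,\dot C_\tau$ for the $\tau$-derivatives of \eqref{eq:fdt}.

The kernel $\dot G_\tau$ is supported in $t\in[\tau,2\tau]$. The kernels $\dot C_\tau$ and $C^{>\tau}$ are constant in $|t|\le\tau$. So \eqref{eq:hk} gives, for $\eps\le\tau$,
\begin{equation}\label{eq:lines}
|\dot G_\tau|\lesssim\tau^{-D}\varrho_\tau^{-A},\qquad|\dot C_\tau|\lesssim\tau^{1-D}\varrho_\tau^{-A},\qquad|C^{>\tau}|\lesssim\tau^{-2\beta}.
\end{equation}
The same bounds hold after applying any powers of $\tau\partial_t$ and $\tau L$. The difference between two regularizations in $[\eps/2,\eps]$ obeys them with an extra factor $\eps/\tau$.

\begin{lemma}\label{lem:X}
The field $X_\eps$ is continuous. For a bounded interval $I$, the variable $\sup_\eps\eps^\alpha\norm{X_\eps}_{L^\infty(I\times M)}$ has all moments.
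\end{lemma}

\subsection{Multilinear forms}

A \emph{$k$-form} is a functional $V(f_1,\dots,f_k)$ given by a signed measure on $(\R\times M)^k$. We measure it after smoothing each argument with the symmetric Markov operator
\[
Q_\tau=(1+\tau L)^{-1}(1-\tau^2\partial_t^2)^{-1}.
\]
Put $V^{\tau,N}(\mathbf z)=V(Q_\tau^N(\cdot,z_1),\dots,Q_\tau^N(\cdot,z_k))$. For smooth arguments,
\begin{equation}\label{eq:rep}
V(f_1,\dots,f_k)=\int V^{\tau,N}(\mathbf z)\prod_j(Q_\tau^{-N}f_j)(z_j)\,d\mathbf z .
\end{equation}

\begin{definition}
We write $V=O_\tau(B)$ if there is $N\ge1$ such that, for every $A$,
\[
|V^{\tau,N}(\mathbf z)|\le C_A\,B\,\tau^{-(k-1)D}\varrho_\tau(\mathbf z)^{-A}.
\]
The integer $N$ and the constants $C_A$ never depend on $\eps$ or on the scales. The form is \emph{local} if $V(f_1,\dots,f_k)=\int a(x)\prod_jf_j(z)\,dz$ for a bounded function $a$.
\end{definition}

\begin{lemma}\label{lem:scale}
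There is $N_0$ with the following property. If $\sigma\le\tau$, $N\ge1$, $N'\ge N+N_0$ and $f=Q_\tau^{N'}(\cdot,z)$, then
\begin{equation}\label{eq:bump}
|f|+\tau|\partial_tf|+\tau|Lf|+\frac\tau\sigma\,|Q_\sigma^{-N}f-f|\lesssim\tau^{-D}\varrho_\tau(\cdot,z)^{-A}.
\end{equation}
Consequently $V=O_\sigma(B)$ implies $V=O_\tau(B)$, with any smoothing order $N'\ge N+N_0$. A local form is $O_\tau(\norm a)$ for every $\tau$.
\end{lemma}

\section{Localization without Taylor expansion}\label{sec:loc}

Let $V$ be a $k$-form, $k\ge2$, that is invariant under time translation. Take $\psi$ with $\int\psi\,dt=1$. We call $V$ \emph{balanced} if
\[
(h_1,\dots,h_k)\mapsto V(\psi\otimes h_1,1\otimes h_2,\dots,1\otimes h_k)
\]
is symmetric. Given a smoothing order $N$, let $\Loc_\sigma V$ be the local form with coefficient
\[
a(x_1)=\int V^{\sigma,N}(\mathbf z)\,dz_2\cdots dz_k .
\]

\begin{prop}\label{prop:loc}
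Let $V$ be balanced and $O_\sigma(B)$ with smoothing order $N$. Then $\norm a\lesssim B$. For every $\eta\in(0,1)$ and $\tau\ge\sigma$,
\[
V-\Loc_\sigma V=O_\tau\big((\sigma/\tau)^{1-\eta}B\big).
\]
\end{prop}

\begin{proof}
The bound on $a$ is immediate. Take $B=1$, $W=V^{\sigma,N}$ and $f_j=Q_\tau^{N+N_0}(\cdot,z_j)$. By Lemma \ref{lem:scale}, $V-\Loc_\sigma V=O_\tau(1)$, with decay of every order. By taking a geometric mean it therefore suffices to prove
\begin{equation}\label{eq:locgoal}
|(V-\Loc_\sigma V)(f_1,\dots,f_k)|\lesssim(\sigma/\tau)\,\tau^{-(k-1)D}.
\end{equation}
All one-point marginals of $|W|$ are bounded. We estimate $f_1$ in $L^1$ and the other arguments in $L^\infty$. By \eqref{eq:rep} and \eqref{eq:bump}, we may replace $V$ by $W$ at the cost of the right side of \eqref{eq:locgoal}. At the same cost we may evaluate every $f_j$ at the time $t$ of the first argument.

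Let $\bar W(x_1,\dots,x_k)$ be the integral of $W$ over the other times. It is symmetric, because $V$ is balanced and $Q_\sigma$ acts in the same way on each argument. So what remains is $\int dt\int\bar W\,\Gamma\,d\mu^{\otimes k}$, where
\[
\Gamma=\frac1{k!}\sum_{\pi}\prod_jf_j(t,x_{\pi(j)})-\frac1k\sum_l\prod_jf_j(t,x_l)
\]
and $\pi$ runs over permutations. Substitute $f_j(t,x_l)=f_j(t,x_1)+\nabla_{jl}$ and expand. The terms of degree zero in the increments $\nabla_{jl}$ cancel. The terms of degree one cancel too, since in both averages they equal
\[
\frac1k\sum_{j,l}\nabla_{jl}\prod_{j'\ne j}f_{j'}(t,x_1).
\]
Hence $|\Gamma|\lesssim\tau^{-(k-2)D}\sum_{j,l}\nabla_{jl}^2$.

The $(x_1,x_l)$-marginal of $|\bar W|$ is at most $C\sigma^{-d_s/2}(1+d(x_1,x_l)/\sigma^{1/d_w})^{-A}$. Apply \eqref{eq:energy} with $r=2^m\sigma^{1/d_w}$ and sum over $m\ge0$. This gives
\[
\int dt\int|\bar W|\,\nabla_{jl}^2\lesssim\sigma\int\langle f_j(t),Lf_j(t)\rangle\,dt\lesssim\frac\sigma\tau\,\tau^{-D},
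\]
which proves \eqref{eq:locgoal}.
\end{proof}

The forms that we need to localize will be balanced because of the next identity.

\begin{lemma}\label{lem:PW}
Consider a connected loopless multigraph on $\{1,\dots,m\}$. To each edge $e$ attach $g_e\in L^1(0,\infty)$, extended by zero, and put $c_e(t)=\frac12\int_{|t|}^\infty g_e$. Let $t_1=0$. Orient each spanning tree $T$ away from the vertex $1$. For an edge $e$ from $j$ to $j'$ put $t_e=t_j-t_{j'}$. Then
\[
\sum_T\int\prod_{e\in T}g_e(t_e)\prod_{e\notin T}c_e(t_e)\,dt_2\cdots dt_m=2^{m-1}\prod_ec_e(0).
\]
\end{lemma}

\begin{proof}
Both sides are multilinear and continuous in the $g_e\in L^1$. So we may take $g_e(t)=r_ee^{-r_et}$ with $r_e>0$. List the vertices as $j_1=1,j_2,\dots,j_m$ in order of decreasing time, and put $J_l=\{j_1,\dots,j_l\}$. Write $r(J,J')$ for the total rate of the edges between $J$ and $J'$.

A tree compatible with this order is a choice, for each $l$, of an edge from $J_l$ to $j_{l+1}$. The $l$-th gap between consecutive times is exponentially damped at rate $r(J_l,J_l^c)$. After cancelling the powers of $2$, the claim becomes
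\[
\sum_{\text{orders}}\ \prod_{l=1}^{m-1}\frac{r(J_l,\{j_{l+1}\})}{r(J_l,J_l^c)}=1 .
\]
The left side is the total probability of the process that adds one vertex at a time, chosen in proportion to its rate of connection to the current set.
\end{proof}

\section{The effective force and its renormalization}\label{sec:ren}

\subsection{The flow equations}

Introduce a formal parameter $\lambda$, later set to $1$, and write the force as
\[
F[\varphi]=-\lambda\varphi^n+\sum_{i\ge1}\ \sum_{b\text{ odd}}\lambda^ic_\eps^{i,b}\varphi^b,\qquad c_{\eps,b}=\sum_ic_\eps^{i,b}.
\]
The \emph{effective force} $F_\tau=\sum_i\lambda^iF^i_\tau$ is the unique formal solution of
\[
F_\tau[\varphi]=F\big[\varphi+G^{\le\tau}F_\tau[\varphi]\big].
\]
Each $F^i_\tau$ is a finite sum over trees with lines $G^{\le\tau}$. It is an odd polynomial of degree at most $i(n-1)+1$. Its value at time $t$ depends only on $\varphi$ in $[t-2(i-1)\tau,t]$. Uniqueness of the formal solution gives
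\begin{equation}\label{eq:flowF}
\partial_\tau F_\tau[\varphi]=\mathrm DF_\tau[\varphi]\,\dot G_\tau F_\tau[\varphi],\qquad
F_1[\varphi]=F_\tau\big[\varphi+(G^{\le1}-G^{\le\tau})F_1[\varphi]\big].
\end{equation}

To compute second moments we take two copies $c=1,2$. They have fields $\varphi_c,\tilde\varphi_c$, parameters $\lambda_c$, and regularizations $\eps_c\in\{\eps,\eps/2\}$. Let
\[
\mathcal A^{\le\tau}=\frac12\sum_{c,c'}\Big\langle\frac\delta{\delta\varphi_c},C^{\le\tau}_{(\eps_c+\eps_{c'})/2}\frac\delta{\delta\varphi_{c'}}\Big\rangle,
\]
and define $\mathcal A^{>\tau}$ and $\dot{\mathcal A}_\tau$ in the same way. Define the formal series $\cV_\tau$ by
\[
e^{\cV_\tau}=e^{\mathcal A^{\le\tau}}\exp\Big(\sum_c\langle\tilde\varphi_c,F_{\eps_c,\tau}[\varphi_c]\rangle\Big).
\]
It is a sum over connected graphs. The vertices are the monomials of $\langle\tilde\varphi,F[\varphi]\rangle$ and the lines are $G^{\le\tau}$ and $C^{\le\tau}$. At each order there are finitely many graphs, with bounded lines of finite range in time.

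Since $F_\tau$ is causal and $\dot G_\tau$ is strictly retarded, $\operatorname{tr}(\dot G_\tau\,\mathrm DF_\tau)=0$. Hence \eqref{eq:flowF} gives Polchinski's equation
\begin{equation}\label{eq:Pol}
\partial_\tau\cV_\tau=e^{-\cV_\tau}\Big(\dot{\mathcal A}_\tau+\sum_c\Big\langle\frac\delta{\delta\varphi_c},\dot G_{\eps_c,\tau}\frac\delta{\delta\tilde\varphi_c}\Big\rangle\Big)e^{\cV_\tau}.
\end{equation}

A Taylor coefficient of $\cV_\tau$ has \emph{type} $(i,p,b)$ if it has total degree $i$ in $(\lambda_1,\lambda_2)$, degree $p$ in $\tilde\varphi$ and degree $b$ in $\varphi$. It is a $(p+b)$-form. It vanishes unless $p\ge1$, $p+b$ is even and $p+b\le i(n-1)+2$. A coefficient with $p=1$ involves a single copy, and we list its $\tilde\varphi$-argument first.

\begin{lemma}\label{lem:bal}
For any choice of counterterms, every coefficient with $p=1$ is balanced.
\end{lemma}

\begin{proof}
Write $F[\varphi](z)=\partial_yU(x,\varphi(z))$. The part of $\cV_\tau$ that is linear in $\tilde\varphi$ is $\langle\tilde\varphi,e^{\mathcal A^{\le\tau}}F_\tau[\varphi]\rangle$. Expanding over labelled trees rooted at $1$, we find that $e^{\mathcal A^{\le\tau}}F_\tau[\varphi](z_1)$ equals
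\[
\sum_m\frac1{(m-1)!}\sum_T\int\partial_1\prod_{(j,j')\in T}G^{\le\tau}(z_j,z_{j'})\partial_j\partial_{j'}\;
e^{\frac12\sum_{j,j'}C^{\le\tau}(z_j,z_{j'})\partial_j\partial_{j'}}\prod_{j=1}^mU(x_j,y_j)\,dz_2\cdots dz_m .
\]
Here $\partial_j=\partial/\partial y_j$, and we set $y_j=\varphi(z_j)$ after differentiating.

Let $\varphi$ be independent of time. Fix the $x_j$ and expand the off-diagonal part of the exponential. The coefficient of $\prod_{j<j'}(\partial_j\partial_{j'})^{k_{jj'}}/k_{jj'}!$ is a sum over the spanning trees of the multigraph with multiplicities $k_{jj'}$. It vanishes if this graph is disconnected. Otherwise, by \eqref{eq:fdt}, its time integral is given by Lemma \ref{lem:PW}, whose right side does not depend on the root.

So for time-independent $\varphi$ the expression has the form
\[
\sum_m\frac1{(m-1)!}\int\partial_1\Omega_m\,d\mu(x_2)\cdots d\mu(x_m),
\]
where $\Omega_m$ is symmetric in the pairs $(x_j,y_j)$. This is the gradient of $\sum_m\frac1{m!}\int\Omega_m\,d\mu^{\otimes m}$. Its Taylor coefficients are therefore symmetric in all arguments.
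\end{proof}

\subsection{The counterterms}

Give $\varphi$ the dimension $\beta$ and $\tilde\varphi$ the dimension $1+\beta$, and put
\begin{equation}\label{eq:omega}
\omega(i,p,b)=i\delta'+p(1+\beta)+b\beta-2(1+\beta).
\end{equation}
Since $\beta$ is irrational, $\omega=0$ only for the type $(1,1,n)$. That coefficient is the bare vertex, and it does not depend on $\tau$ or $\eps$.

We call a type \emph{divergent} if $\omega<0$. A divergent type has $p=1$, $b\le n-2$ odd, $i\le i_*$ and
\begin{equation}\label{eq:worst}
\omega\ge\delta'-1 .
\end{equation}
We put $c_\eps^{i,b}=0$ unless $(i,1,b)$ is divergent. Fix $\kappa'\in(0,\delta/2)$ smaller than every positive value of $\omega$ with $i\le2i_*$.

\begin{prop}\label{prop:ren}
The counterterms can be chosen with $\norm{c_\eps^{i,b}}\lesssim\eps^{\omega(i,1,b)}$ so that the following holds. Let $V_\tau$ be a coefficient with $i\le2i_*$, and let $\Delta V_\tau$ be its difference for two choices of $(\eps_1,\eps_2)\in\{\eps,\eps/2\}^2$. Then for $\eps\le\tau\le1$,
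\begin{equation}\label{eq:ind}
V_\tau=O_\tau(\tau^\omega),\qquad\Delta V_\tau=O_\tau\big((\eps/\tau)^{\kappa'}\tau^\omega\big).
\end{equation}
\end{prop}

\begin{proof}
We use induction on increasing $i$ and, for fixed $i$, on decreasing $p+b$. All values of $\eps$ are treated together. The bare vertex satisfies \eqref{eq:ind}, so consider any other type. Let $V^\circ_\eps$ be $V_\eps$ minus the counterterm of the same type, if there is one. It involves only counterterms that have already been chosen.

\smallskip\noindent\emph{Step 1: the initial scale.} We claim that $V^\circ_\eps=O_\eps(\eps^\omega)$. At $\tau=\eps$, \eqref{eq:hk} gives
\[
|G^{\le\eps}|\lesssim\eps^{1-D}\varrho_\eps^{-A},\qquad|C^{\le\eps}|\lesssim\eps^{2-D}\varrho_\eps^{-A}.
\]
In each graph choose a spanning tree. Integrate along its lines, and bound the other lines by their suprema. Use $D<2+2\beta$. A line whose two ends have total dimension $s$ then contributes $\eps^{-s}$ off the tree and $\eps^{2+2\beta-s}$ on it. A vertex contributes $\eps$ to the power \eqref{eq:omega} of its own type. The product is $\eps^\omega$. The tree lines give decay in $\varrho_\eps$, and smoothing with \eqref{eq:bump} gives the pointwise bound.

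\smallskip\noindent\emph{Step 2: the derivative.} By \eqref{eq:Pol}, $\dot V_\tau=\partial_\tau V_\tau$ is a finite sum of two kinds of terms. Either a line $\dot G_\tau$ or $\dot C_\tau$ joins two arguments of one coefficient, which has the same $i$ and two more arguments. Or it joins two coefficients of smaller $i$. In both cases the induction hypothesis applies.

Use \eqref{eq:rep} to move $Q_\tau^{-N}$ onto the line, and apply \eqref{eq:lines}. A line whose ends have total dimension $s$ contributes $\tau^{-1-s}$ in the first case and $\tau^{1+2\beta-s}$ in the second. By \eqref{eq:omega} the total exponent is $\omega-1$ in both cases. Differences are estimated one factor at a time. Thus
\begin{equation}\label{eq:dot}
\dot V_\tau=O_\tau(\tau^{\omega-1}),\qquad\Delta\dot V_\tau=O_\tau\big((\eps/\tau)^{\kappa'}\tau^{\omega-1}\big).
\end{equation}

\noindent\emph{Step 3: $\omega>0$.} Write $V_\tau=V_\eps+\int_\eps^\tau\dot V_\sigma\,d\sigma$ and apply Lemma \ref{lem:scale}. Since $\kappa'<\omega$, both bounds in \eqref{eq:ind} follow.

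\smallskip\noindent\emph{Step 4: $\omega<0$.} Only one copy is involved. The forms $V^\circ_\eps$, $\dot V_\sigma$ and $\Delta\dot V_\sigma$ are balanced by Lemma \ref{lem:bal}. Fix a smoothing order $N>N_0$ for which Steps 1 and 2 hold. Define $c_\eps^{i,b}$ as the coefficient of the local form
\begin{equation}\label{eq:ct}
-\Loc_\eps V^\circ_\eps-\int_\eps^1\Loc_\sigma\dot V_\sigma\,d\sigma,
\end{equation}
computed with regularization $\eps$. Then $\norm{c_\eps^{i,b}}\lesssim\eps^\omega$. For either regularization $\eps'\in\{\eps,\eps/2\}$ we obtain
\[
V_\tau=(1-\Loc_{\eps'})V^\circ_{\eps'}+\int_{\eps'}^\tau(1-\Loc_\sigma)\dot V_\sigma\,d\sigma-\int_\tau^1\Loc_\sigma\dot V_\sigma\,d\sigma .
\]
Apply Proposition \ref{prop:loc} with $\eta=\delta'/2$. By \eqref{eq:worst} we have $\omega+1-\eta>\kappa'$. So the first term, and the part $\sigma\le\eps$ of the second, are $O_\tau((\eps/\tau)^{\kappa'}\tau^\omega)$. The remaining integrals are $O_\tau(\tau^\omega)$ by \eqref{eq:dot}. Their differences are $O_\tau((\eps/\tau)^{\kappa'}\tau^\omega)$, because $\Loc_\sigma$ is linear.
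\end{proof}

\begin{remark}
One may add fixed bounded functions to the $c_\eps^{1,b}$. This adds a form $O_\tau(1)$ with zero difference in Step 4 and changes nothing else. So all our results hold with any odd lower order terms in \eqref{eq:formal}.
\end{remark}

\subsection{Stochastic estimates}

Fix a large $N$. For a smooth function $f$ and a locally bounded function $Z$, put
\begin{align*}
\norm f_{\tau,t}&=\sum_{j\le2N,\ j'\le N}\norm{(\tau\partial_t)^j(\tau L)^{j'}f}_{L^\infty([t-2i_*\tau,\,t]\times M)},\\
[Z]_{\tau,t}&=\sup_f\Big|\int Zf\Big|.
\end{align*}
The supremum runs over test functions supported in $[t-\tau,t]\times M$ for which the same sum, formed with $L^1$ norms, is at most $1$. A partition of unity in time gives
\begin{equation}\label{eq:finer}
[Z]_{\tau,t}\lesssim\sup_{t-\tau+\sigma\le t'\le t}[Z]_{\sigma,t'},\qquad\sigma\le\tau .
\end{equation}
For all $\eps$ and $\tau$, \eqref{eq:hk} gives
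\begin{equation}\label{eq:Gdot}
|(\tau\partial_t)^j(\tau L)^{j'}\dot G_\tau Z(t,x)|\lesssim[Z]_{\tau,t-\tau}.
\end{equation}
The difference between $\eps$ and $\eps/2$ gains a factor $1\wedge(\eps/\tau)$ here.

Now set $\lambda=1$ and define
\begin{gather*}
F^{i,m}_\tau=\frac1{m!}\mathrm D^mF^i_\tau[X],\qquad\sF_\tau[\varphi]=\sum_{i\le i_*}F^i_\tau[X+\varphi],\qquad Y=\sF_1[0],\\
\Phi_\eps=X+GY,\qquad\Psi_\tau=G^{>\tau}Y .
\end{gather*}
Let $\ell=\ell(i,m)=i(n-1)+1-m$. Note that
\begin{equation}\label{eq:ell}
i-1-\ell\alpha=i\delta-1-\alpha+m\alpha .
\end{equation}

\begin{prop}\label{prop:stoch}
Let $\kappa=\kappa'/4$ and let $I$ be a bounded interval. There is a random variable $\Xi\ge1$ with all moments, whose law depends only on the length of $I$, with the following property. For all $\eps$, $\tau\le1$, $t\in I$ and $i\le i_*$,
\begin{gather}
[F^{i,m}_\tau(f_1,\dots,f_m)]_{\tau,t}\le C\tau^{i-1}(\Xi\tau^{-\alpha})^{\ell}\prod_j\norm{f_j}_{\tau,t},\label{eq:S1}\\
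\norm{\Psi_\tau}_{\tau,t}\le\Xi\tau^{-\alpha},\qquad[\sF_\tau[\Psi_\tau]-Y]_{\tau,t}\le\Xi\tau^{\delta-1}.\label{eq:S2}
\end{gather}
The differences between the regularizations $\eps$ and $\eps/2$ satisfy the same bounds with an extra factor $(\eps/\tau)^\kappa$. Moreover $\norm{X_\eps(t)}+\norm{\Phi_\eps(t)}\le\Xi\eps^{-\alpha}$, and Theorem \ref{thm:main}(i) holds.
\end{prop}

\begin{proof}
We enlarge $\Xi$ and $I$ finitely many times. The forms $F^{i,m}_\tau$ have finite memory. A smooth function on the window $[t-2i_*\tau,t]$ extends to all times, by reflection and cutoff in time, with comparable norms. So in \eqref{eq:S1} we may use global norms of the $f_j$.

\smallskip\noindent\emph{Step 1: direct bounds.} If $\ell=0$, the trees contain only bare vertices and no $X$. On $L^\infty$ the operator $G^{\le\tau}$ has norm at most $2\tau$. Its difference has norm $\lesssim\int_0^{2\tau}(1\wedge\eps/s)\,ds\lesssim\tau(\eps/\tau)^\kappa$. This proves \eqref{eq:S1} and its difference version.

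If $\tau\le\eps$, bound every tree in $L^\infty$. A counterterm of type $(i',1,b)$ is $\lesssim\tau^{i'\delta-1+(b-1)\alpha}$, and $|X|\le\Xi\tau^{-\alpha}$ by Lemma \ref{lem:X}. This gives \eqref{eq:S1}, even with supremum norms on both sides.

\smallskip\noindent\emph{Step 2: second moments.} Let $\ell\ge1$ and $\eps\le\tau$. For a polynomial functional $\mathcal P$ we have $\E\mathcal P[X+\varphi]=e^{\mathcal A^{>\tau}}e^{\mathcal A^{\le\tau}}\mathcal P[\varphi]$. Hence
\[
\E\prod_{c=1,2}\langle\tilde\varphi_c,F_{\eps_c,\tau}[X_{\eps_c}+\varphi_c]\rangle=e^{\mathcal A^{>\tau}}\big(\cV_\tau^{11}+\cV_\tau^{10}\cV_\tau^{01}\big),
\]
where the superscripts are the degrees in $\tilde\varphi_1$ and $\tilde\varphi_2$. Take the coefficient of degree $i$ in each $\lambda_c$ and degree $m$ in each $\varphi_c$. Let $W_\eps=(F^{i,m}_\tau)^{\tau,N}$, viewed as a function of $m+1$ points.

By \eqref{eq:lines}, each line $C^{>\tau}$ costs $\tau^{-2\beta}$. This cancels the dimension of the two arguments that it joins. So Proposition \ref{prop:ren} gives
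\[
|\E W_{\eps_1}(\mathbf z)W_{\eps_2}(\mathbf z)|\lesssim\tau^{2(i-1-\ell\beta)-2mD}\varrho_\tau(\mathbf z)^{-A}.
\]
For the term $\cV^{11}$ we used $\tau^{-D}\le\tau^{-2-2\beta}$. The differences between choices of $(\eps_1,\eps_2)$ gain $(\eps/\tau)^{\kappa'}$. Therefore $\E|W_\eps-W_{\eps/2}|^2$ gains this factor too.

These variables lie in a fixed sum of Wiener chaoses, so all their moments are comparable. Thus $\int|W_\eps-W_{\eps/2}|\,dz_1\cdots dz_m$ has $L^q(\mathbb P)$ norm $\lesssim(\eps/\tau)^{\kappa'/2}\tau^{i-1-\ell\beta}$, uniformly in the first point $z_0$. Increase $N$ by $N_0+1$ and apply H\"older's inequality to the additional smoothing in $z_0$. This bounds the supremum over $z_0\in I\times M$ at the cost of a factor $\tau^{-D/q}$.

Take $q$ so large that $D/q<\alpha-\beta$. Since $\ell\ge1$, the resulting bounds, divided by $(\eps/\tau)^\kappa\tau^{i-1-\ell\alpha}$, are summable over dyadic $\eps\le\tau\le1$. By \eqref{eq:rep} this proves the difference version of \eqref{eq:S1} for dyadic $\tau\ge\eps$. Telescoping in $\eps$ from $\eps=\tau\wedge\frac12$ gives \eqref{eq:S1} itself. For $\tau<\eps$ the difference version follows from Step 1.

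For general $\tau$, integrate the first equation in \eqref{eq:flowF} from the nearest smaller dyadic scale, and use \eqref{eq:Gdot} and induction on $i$. The numbers $\ell$ of the two factors add up, so the exponents match.

\smallskip\noindent\emph{Step 3: proof of \eqref{eq:S2}.} Let $Y^i=F_1^{i,0}$ and $\Psi^i_\tau=\int_\tau^1\dot G_\sigma Y^i\,d\sigma$. By \eqref{eq:flowF},
\begin{equation}\label{eq:Yi}
Y^i=\sum_{i'+j_1+\dots+j_m=i}F^{i',m}_\tau(\Psi^{j_1}_\tau,\dots,\Psi^{j_m}_\tau).
\end{equation}
We claim that, up to powers of $\Xi$,
\[
[Y^i]_{\tau,t}\lesssim\tau^{\min(i\delta-\alpha,\delta)-1},\qquad\norm{\Psi^i_\tau}_{\tau,t}\lesssim\tau^{\min(i\delta-\alpha,0)}.
\]
The second bound follows from the first by \eqref{eq:Gdot}, because $i\delta\ne\alpha$. Given the second bound for smaller indices, \eqref{eq:S1} and \eqref{eq:ell} bound a term of \eqref{eq:Yi} by $\tau$ to the power
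\begin{equation}\label{eq:expo}
i'\delta-1-\alpha+\sum_l\min(j_l\delta,\alpha)\ \ge\ \min(i\delta-\alpha,\delta)-1 .
\end{equation}
This proves the claim by induction.

Next, $\Psi_\tau=\sum_{i\le i_*}\Psi^i_\tau+G^{>1}Y$. The last term is smooth. Its norms are bounded by an exponentially weighted sum of the variables $[Y]_{1,t'}$ over past unit intervals, and this sum has all moments. This gives the first bound in \eqref{eq:S2}.

By \eqref{eq:Yi}, $\sF_\tau[\Psi_\tau]-Y$ consists of terms of total order $i>i_*$ and terms that contain $G^{>1}Y$. By \eqref{eq:expo} and \eqref{eq:ell}, both kinds have exponent at least $\delta-1$. Differences are estimated one factor at a time, using $(\eps/\sigma)^\kappa\le(\eps/\tau)^\kappa$ for $\sigma\ge\tau$.

\smallskip\noindent\emph{Step 4: the field $\Phi_\eps$.} Take $\tau=\eps$ in \eqref{eq:Yi} and use the supremum bounds of Step 1. This gives $|Y|\le\Xi\eps^{-1-\alpha}$. Hence $\Phi_\eps=X+G^{\le\eps}Y+\Psi_\eps$ is bounded as claimed.

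For a test function $f$, we have $(X_\eps-X_{\eps/2})(f)=X_{\eps/2}((P_{\eps/4}-1)f)=O(\Xi\eps^{1-\alpha})$. The differences of $(GY)(f)$ are $O(\eps^\kappa)$, by the bounds on $[Y]_{1,t'}$ and their exponentially weighted sum. Both are summable over dyadic $\eps$.
\end{proof}

\section{Solution theory for the remainder equation}\label{sec:sol}

This section is deterministic apart from Section \ref{sec:stab}. Put $u_\eps=\Phi_\eps+w$ and start at time $0$. Then \eqref{eq:reg} becomes
\begin{equation}\label{eq:w}
w(t)=e^{-t}P_tv+\int_0^tG(t-s)Z(s)\,ds,\qquad Z=F_\eps(\Phi_\eps+w)-Y .
\end{equation}
For fixed $\eps$ this has a unique continuous solution until $\norm{w(t)}$ explodes. Our task is to bound it uniformly in $\eps$.

\subsection{Local well-posedness of the remainder equation}

The effective force at scale $\tau$ looks back a time of order $\tau$. To avoid negative times, we use it at time $t$ only when $\tau$ is small compared with $t$. Let $K=10i_*$ and $\gamma=\delta/2$, so that $\kappa<\gamma/2$. Given $T'\le T\le1$, put
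\[
\cW=\{(\tau,t):K\tau\le t\le T'\},\qquad\cW'=\{(\tau,t):4K\tau\le t\le T'\},
\]
and
\[
\mathsf m(\tau)=\tau^{-1}(\tau/T)^\gamma,\qquad\mathsf r(\tau,t)=t^{-1}(t/T)^\gamma(\tau/t)^{1/2}.
\]
Then $\mathsf r\le\mathsf m$ on $\cW$, and $\mathsf r\asymp\mathsf m$ on $\cW\setminus\cW'$.

\begin{lemma}[Schauder estimate]\label{lem:sch}
Let $Z$ be bounded, with $[Z]_{\tau,t}\le B\,\mathsf m(\tau)$ on $\cW'$. Then for every $\eps$ and $t\le T'$,
\[
\Big\|\int_0^tG_\eps(t-s)Z(s)\,ds\Big\|\lesssim B,\qquad\Big\|\int_0^t(G_\eps-G_{\eps/2})(t-s)Z(s)\,ds\Big\|\lesssim B(\eps/T)^\kappa .
\]
\end{lemma}

\begin{proof}
Take a smooth partition of unity $(\psi_j)$ of $(0,t)$. Choose it so that $\psi_j$ is supported in an interval whose length $\tau_j$ is a small fixed multiple of its distance to $\{0,t\}$. By \eqref{eq:hk}, the function $\psi_j(s)G(t-s;x,\cdot)$ is $C\tau_j$ times an admissible test function at scale $\tau_j$. It therefore contributes $\lesssim B(\tau_j/T)^\gamma$. Each dyadic size of $\tau_j$ occurs boundedly often, so we can sum. For the difference, each term gains $(\eps/\tau_j)^\kappa$, and $\kappa<\gamma$.
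\end{proof}

\begin{prop}\label{prop:step}
There is $\theta\in(0,1/n)$ with the following property. Let $\Xi$ belong to an interval containing $[0,1]$, and suppose
\[
\cN\ge\cN_*:=(\theta^{-1-\alpha}\Xi)^{1/\delta},\qquad T=\theta\cN^{1-n},\qquad\norm v\le\cN .
\]
\begin{enumerate}
\item[(a)] The solution $w$ exists on $[0,T]$ and $\norm{w(t)}\le2\cN$ there. The function $w(T)$ lies in a compact subset of $C(M)$ that depends only on $\cN$.
\item[(b)] If $\eps\le\theta^2T$, then $\norm{w(T)}\le(1-\theta/2)\cN$.
\item[(c)] Let $w'$ be the solution with regularization $\eps'\in\{\eps,\eps/2\}$ and datum $v'$, where $\norm{v'}\le\cN$. Then
\[
\sup_{t\le T}\norm{w(t)-w'(t)}\le2\norm{v-v'}+1_{\eps'\ne\eps}\,(\eps/T)^\kappa\cN .
\]
If $\eps'=\eps\le T$, then $w(T)-w'(T)=P_{\eps/2}h$ with $\norm h\le2\norm{v-v'}$.
\end{enumerate}
\end{prop}

\begin{proof}
No implicit constant below depends on $\theta$. Suppose $\norm{w(t)}\le2\cN$ on $[0,T']$, where $T'\le T$. For $\tau\le T$ put $\Lambda_\tau=\cN(T/\tau)^\alpha$. Our hypotheses say that
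\begin{equation}\label{eq:small}
\Xi\tau^{-\alpha}\le\theta\Lambda_\tau,\qquad q_\tau:=\tau\Lambda_\tau^{n-1}=\theta(\tau/T)^\delta\le\theta .
\end{equation}

\noindent\emph{Step 1: decomposition at scale $\tau$.} For $t\ge2\tau$, write Duhamel's formula from time $t-s$ and average over $s$. This gives
\begin{equation}\label{eq:J}
w_\tau(t):=w(t)-G^{\le\tau}Z(t)=-\int\tau^{-1}\chi'(s/\tau)\,e^{-s}P_sw(t-s)\,ds .
\end{equation}
So $\norm{w_\tau}_{\tau,t}\lesssim\cN$ on $\cW$. Put
\[
\varphi_\tau=u_\eps-X-G^{\le\tau}F_\eps(u_\eps)=\Psi_\tau+w_\tau,\qquad R_\tau=F_\eps(u_\eps)-\sF_\tau[\varphi_\tau].
\]
Then $\norm{\varphi_\tau}_{\tau,t}\lesssim\Lambda_\tau$, and
\[
Z-R_\tau=\big(\sF_\tau[\Psi_\tau+w_\tau]-\sF_\tau[\Psi_\tau]\big)+\big(\sF_\tau[\Psi_\tau]-Y\big).
\]
Every monomial in the first bracket contains a factor $w_\tau$. We bound these monomials by \eqref{eq:S1}, \eqref{eq:S2} and \eqref{eq:small}. Those of order $i\ge2$ are $\lesssim\cN q_\tau^2/\tau$. One monomial of order $1$ is $-w_\tau^n$. Each of the others has a factor $\Xi\tau^{-\alpha}$, and so is $\lesssim\theta\cN q_\tau/\tau$. The second bracket obeys this last bound too. Since $\cN^n\le\cN q_\tau/\tau$, we get on $\cW$
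\begin{equation}\label{eq:dec}
[Z-R_\tau+w_\tau^n]_{\tau,t}\lesssim\theta\cN q_\tau/\tau\le\theta^2\cN\mathsf m(\tau),\qquad[Z-R_\tau]_{\tau,t}\lesssim\cN q_\tau/\tau\le\theta\cN\mathsf m(\tau).
\end{equation}

\noindent\emph{Step 2: the remainder.} We have $R_0=0$ and $\partial_\sigma\varphi_\sigma=-\dot G_\sigma F_\eps(u_\eps)$. So \eqref{eq:flowF} gives
\begin{equation}\label{eq:R}
\partial_\sigma R_\sigma=H_\sigma+\mathrm D\sF_\sigma[\varphi_\sigma]\dot G_\sigma R_\sigma,\qquad H_\sigma=\sum_{\substack{i,j\le i_*\\i+j>i_*}}\mathrm DF^i_\sigma[X+\varphi_\sigma]\,\dot G_\sigma F^j_\sigma[X+\varphi_\sigma].
\end{equation}
Let $\mathcal R$ and $\mathcal R'$ be the suprema of $[R_\tau]_{\tau,t}/\mathsf r(\tau,t)$ over $\cW$ and $\cW'$. They are finite, because $|R_\tau|\le C_\eps\tau$ for fixed $\eps$.

Let $(\tau,t)\in\cW'$. Integrate \eqref{eq:R} over $\sigma\le\tau$ and use \eqref{eq:finer}. Only times in $[t/2,t]$ occur, and $R_\sigma$ is tested only in $\cW$. By \eqref{eq:S1} and \eqref{eq:Gdot}, the two terms of \eqref{eq:R} are bounded at scale $\sigma$ by constant multiples of
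\begin{equation}\label{eq:two}
\sigma^{-2}q_\sigma^{i_*+1}\Lambda_\sigma\le\theta^2\cN T^{-2}\qquad\text{and}\qquad\sigma^{-1}q_\sigma\,\mathcal R\,\mathsf r(\sigma,t).
\end{equation}
The first inequality uses $i_*\delta\ge2+\alpha$. Since $\tau^{1/2}T^{-3/2}\le\mathsf r(\tau,t)$, integration gives
\[
\mathcal R'\lesssim\theta^2\cN+\theta\mathcal R .
\]

Now let $(\tau,t)\in\cW\setminus\cW'$. By \eqref{eq:finer}, $[Z]_{\tau,t}$ is controlled by the norms of $Z$ at scale $\tau/8$, at points of $\cW'$. Using \eqref{eq:dec} at both scales gives
\[
\mathcal R\lesssim\theta\cN+\mathcal R'.
\]
For small $\theta$ we conclude that
\begin{equation}\label{eq:Zb}
\mathcal R\lesssim\theta\cN,\qquad\mathcal R'\lesssim\theta^2\cN,\qquad[Z]_{\tau,t}\lesssim\theta\cN\mathsf m(\tau)\ \text{ on }\cW .
\end{equation}

\noindent\emph{Step 3: proof of (a) and (b).} Put $v_t=e^{-t}P_tv$. Lemma \ref{lem:sch} gives
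\begin{equation}\label{eq:close}
\norm{w(t)-v_t}\lesssim\theta\cN .
\end{equation}
For small $\theta$ this improves the bound $2\cN$. By continuity we may take $T'=T$.

Write $w-w_\tau=\int_0^\tau\dot G_\sigma Z\,d\sigma$. By \eqref{eq:Gdot} and \eqref{eq:Zb}, we have $|w-w_\tau|\lesssim\theta\cN(\tau/T)^\gamma$ on $[t-\tau,t]$ whenever $(\tau,t)\in\cW'$. By \eqref{eq:J}, $w_\tau(T)$ lies in the image of the ball of radius $2\cN$ under the compact operator $P_\tau$. This proves (a).

The same bound, with \eqref{eq:dec} and \eqref{eq:Zb}, gives $[Z+w^n]_{\tau,t}\lesssim\theta^2\cN\mathsf m(\tau)$ on $\cW'$. So by Lemma \ref{lem:sch} we may replace $Z$ by $-w^n$ in \eqref{eq:w}, with an error $O(\theta^2\cN)$. By \eqref{eq:close} we may then replace $w(s)$ by $v_s$, with an error of the same size. Replacing $G_\eps$ by $G_0$ costs $C\cN^n\sqrt{\eps T}\lesssim\theta^2\cN$. Therefore
\begin{equation}\label{eq:euler}
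w(T)=\frac1T\int_0^Te^{-(T-s)}P_{T-s}\big(v_s-Tv_s^n\big)\,ds+O(\theta^2\cN).
\end{equation}
The map $y\mapsto y-Ty^n$ is odd and increasing on $[-\cN,\cN]$. So $|v_s-Tv_s^n|\le(1-\theta)\cN$, and (b) follows.

\smallskip\noindent\emph{Step 4: proof of (c).} Let $\Delta$ denote the difference between the two solutions. Put
\[
\mathsf e=\cN^{-1}\sup_{t\le T}\norm{\Delta w(t)}+1_{\eps'\ne\eps}(\eps/T)^\kappa .
\]
By Proposition \ref{prop:stoch}, \eqref{eq:Gdot} and \eqref{eq:J}, the difference of each of
\[
F^{i,m}_\tau,\qquad\dot G_\tau,\qquad\Psi_\tau,\qquad\sF_\tau[\Psi_\tau]-Y,\qquad w_\tau
\]
satisfies the bound used above for that object, multiplied by $C\mathsf e(T/\tau)^\kappa$. All the expressions in Steps 1 and 2 are multilinear in these objects and in $R_\sigma$.

The extra factor is affordable, since $q_\tau(T/\tau)^\kappa\le\theta(\tau/T)^\gamma$ and $\kappa<\frac12$. Thus \eqref{eq:dec} gives $[\Delta(Z-R_\tau)]_{\tau,t}\lesssim\mathsf e\theta\cN\mathsf m(\tau)$. Let $\mathcal R_\Delta$ and $\mathcal R'_\Delta$ be the suprema for $\Delta R$. Then \eqref{eq:two} and \eqref{eq:Zb} give
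\[
\mathcal R'_\Delta\lesssim\mathsf e\theta^2\cN+\theta\mathcal R_\Delta,\qquad\mathcal R_\Delta\lesssim\mathsf e\theta\cN+\mathcal R'_\Delta .
\]
Hence $[\Delta Z]_{\tau,t}\lesssim\mathsf e\theta\cN\mathsf m(\tau)$. Both parts of Lemma \ref{lem:sch} now give
\[
\sup_{t\le T}\norm{\Delta w(t)}\le\norm{\Delta v}+C\theta\cN\mathsf e .
\]
For small $\theta$ this is the first claim. For the second, take
\[
h=e^{-T}P_{T-\eps/2}\Delta v+\int_0^TG_{\eps/2}(T-s)\Delta Z(s)\,ds
\]
and apply Lemma \ref{lem:sch} once more.
\end{proof}

\begin{remark}\label{rem:force}
Add a term $P_\eps f$ to \eqref{eq:reg}, where $f\in\mathcal S$ and $\max_{j\le N}\norm{L^jf}\le\theta\cN^n$. Then (a) and (b) remain true. Indeed, \eqref{eq:w} and \eqref{eq:J} acquire the terms $G(1_{t>0}f)$ and $G^{\le\tau}f$. The first is $O(\theta^2\cN)$ in the supremum norm, and the second is $O(\theta^2\cN)$ in the norm $\norm\cdot_{\tau,t}$. Nothing else changes.
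\end{remark}

\subsection{Global Solution and Coming Down from Infinity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) is contained in Proposition \ref{prop:stoch}. Let $\Xi$ belong to $[s,s'+1]$. Take $\cN\ge\max(\norm v,\cN_*)$ and $\eps\le\theta^3\cN^{1-n}$.

By Proposition \ref{prop:step}(b), we can repeat the step of length $T=\theta\cN^{1-n}$ with the same $\cN$ until we reach $s'$. So $w_\eps$ exists on $[s,s']$. Iterating (c) gives
\begin{equation}\label{eq:cauchy}
\sup_{[s,s']}\norm{w_\eps-w_{\eps/2}}\le C(\cN,s'-s)\,\eps^\kappa .
\end{equation}
It also gives a Lipschitz bound in $v$ that is uniform in $\eps$. This proves (ii). The flow property and the Lipschitz bound pass to the limit.

Now iterate with $\cN_0=\cN$ and $\cN_{k+1}=\max((1-\theta/2)\cN_k,\cN_*)$. During the $k$-th step, $\norm{w_\eps}\le2\cN_k$. If $\cN_k>\cN_*$, the time elapsed by the end of that step is a geometric sum, and so is $\lesssim\cN_k^{1-n}$. Hence
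\begin{equation}\label{eq:cdi}
\norm{w_\eps(t)}\le C(t-s)^{-1/(n-1)}+2\cN_*\qquad\text{whenever }\eps\le\theta^3\cN^{1-n}.
\end{equation}
Let $\eps\to0$. If $t-s>1$, apply the resulting bound from time $t-1$. This proves (iii).
\end{proof}

\subsection{Dependence on the operator}\label{sec:stab}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
All constants so far depend only on $n$ and on the constants in Assumption \ref{A}. In particular the moments of $\Xi$ are bounded uniformly in $j$. By \eqref{eq:cauchy} and Step 4 of Proposition \ref{prop:stoch}, the convergence as $\eps\to0$ holds in probability uniformly in $j$. So it suffices to treat a fixed small $\eps$.

For fixed $\eps$, the lines and the kernels of $Q^N_\sigma$, $\sigma\ge\eps$, converge as $j\to\infty$, and they have common integrable bounds. By induction, \eqref{eq:ct} is an integral of finitely many products of these kernels. So the counterterms converge pointwise and boundedly.

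Next, $\sup_z\E|X^j_\eps(z)-X_\eps(z)|^2\to0$. The argument for Lemma \ref{lem:X} upgrades this to locally uniform convergence in probability. Dominated convergence then gives convergence of $Y^j_\eps$, and locally uniform convergence of $\Phi^j_\eps$. Finally, $P^j_tv\to P_tv$ locally uniformly. Gronwall's inequality applied to \eqref{eq:w} shows that $w^j_\eps\to w_\eps$ before the explosion time of $w_\eps$.
\end{proof}

\section{Stationary solutions and the invariant measure}\label{sec:inv}

We first show that the starting point does not affect null events.

\begin{lemma}\label{lem:ac}
Let $\xi$ be a white noise with respect to a filtration $(\mathcal F_t)$. Let $v,v'\in C(M)$ and $\eta\in\R$ be $\mathcal F_0$-measurable, and let $u,u'$ be the solutions started from $v,v'$ at time $0$. For every $t_0>0$, the law of $(\eta,u|_{(t_0,\infty)})$ is absolutely continuous with respect to that of $(\eta,u'|_{(t_0,\infty)})$.
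\end{lemma}

\begin{proof}
Let $S^\eps$ be the flow of \eqref{eq:w}. Let $\vartheta$ be smooth, with values in $[0,1]$, equal to $0$ before $t_0/2$ and to $1$ after $t_0$. Put $v^t=v'+\vartheta(t)(v-v')$ and $\bar u(t)=\Phi_\eps(t)+S^\eps_{0,t}v^t$.

Then $\bar u$ starts at $u'_\eps(0)$, and it equals $u_\eps$ after time $t_0$. It solves \eqref{eq:reg} with $\xi$ replaced by $\xi+h$, where the adapted process $h$ is determined by
\[
P_{\eps/2}h(t)=\vartheta'(t)\,\mathrm DS^\eps_{0,t}(v^t)(v-v').
\]
Let $E_r=\{\Xi+\norm v+\norm{v'}\le r\}$, where $\Xi$ belongs to $[0,t_0+1]$. On $E_r$, for small $\eps$, Proposition \ref{prop:step}(c) shows that $h$ exists and that $\norm h\le C_r$. The constant does not depend on $\eps$. Replace $h$ by $0$ whenever it is undefined or violates this bound. This changes nothing on $E_r$.

Let $g$ be a continuous function, with values in $[0,1]$, of $\eta$ and of finitely many pairings supported in $(t_0,\infty)$. Set $g=0$ in case of explosion. Girsanov's theorem and the Cauchy--Schwarz inequality give
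\[
\E[g(\eta,u_\eps)1_{E_r}]\le C'_r\,\E[g(\eta,u'_\eps)]^{1/2}.
\]
Let $\eps\to0$. The inequality extends by density to all measurable $g$ with values in $[0,1]$. Letting $r\to\infty$ proves the lemma.
\end{proof}

Replace $F_\eps$ by $\hat F_\eps$. The equation for $\phi$ is then a gradient system with Lipschitz drift, and it is reversible for the measure \eqref{eq:gibbs} (see \cite[Section 8.6]{DZ}). Let $\hat u_\eps=P_{\eps/2}\phi$ be its two-sided stationary version, taken jointly with its driving noise. Put $\hat w_\eps=\hat u_\eps-\Phi_\eps$.

\begin{lemma}\label{lem:tight}
Fix $s'>s+1$, and let $\Xi$ belong to $[s,s'+1]$. With probability tending to $1$ as $\eps\to0$, the field $\hat u_\eps$ solves \eqref{eq:reg} on $[s+\frac12,s']$, and $\norm{\hat w_\eps(t)}\le C\cN_*$ on $[s+1,s']$.
\end{lemma}

\begin{proof}
We may work on the event $\{\Xi\le r\}$ with $r$ fixed. There $\norm{X_\eps}+\norm{\Phi_\eps}=o(\cN_\eps)$, because $\zeta>\alpha$. Also $\norm{c_{\eps,b}}\lesssim\eps^{-(n-b)\alpha}=o(\cN_\eps^{n-b})$.

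We have $\hat U_\eps\lesssim\cN_\eps^{n+1}$ everywhere, and $|\hat U_\eps(y)|\lesssim\cN_\eps^{n+1}$ for $|y|\le\cN_\eps$. So the density \eqref{eq:gibbs}, once normalized, is at most $\exp(C\cN_\eps^{n+1})$. Gaussian concentration for $\norm{X_\eps(s)}$ then gives $\norm{\hat u_\eps(s)}\le\eps^{-A}$ with probability tending to $1$, for some fixed $A$.

Put $y=\hat u_\eps-X_\eps$ and $\pi(y)=y\min(|y|,\cN_\eps)^{n-1}$. The function $\pi$ is $n\cN_\eps^{n-1}$-Lipschitz, and
\[
\cL y=-P_\eps\pi(y)+o(1)\,\cN_\eps^{n-1}(\norm y+\cN_\eps).
\]
Suppose $\norm y\le\cN$ at some time, where $\cN\ge\cN_\eps/4$. Take $T=\theta'\cN_\eps^{1-n}$ with $\theta'$ small and fixed. Then $\eps/T\to0$, because $(n-1)\zeta<1$. Gronwall's inequality gives the analogue of \eqref{eq:close}, and hence of \eqref{eq:euler} with $\pi(v_s)$ in place of $v_s^n$. So after time $T$,
\[
\norm y\le\big(1-4^{1-n}\theta'+C\theta'^2+o(1)\big)\cN .
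\]
After $O(\log\frac1\eps)$ such steps, which take a total time $o(1)$, we have $\norm{\hat w_\eps}\le\cN_\eps/3$.

From this time on, apply Proposition \ref{prop:step} with $\cN=\cN_\eps/3$. The solution of \eqref{eq:reg} stays bounded by $\cN_\eps$, so it coincides with $\hat u_\eps$. Now use \eqref{eq:cdi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
\emph{Existence.} By Lemma \ref{lem:tight} and Proposition \ref{prop:step}(a), $\hat w_\eps(k)$ is tight in $C(M)$ for each $k\in\mathbb Z$. Pass to a subsequence along which $(\xi,(\hat w_\eps(k))_k)$ converges in law. The flows $S^\eps$ converge to $S$ uniformly on bounded sets. The flow $S$ is measurable in $\xi$ and continuous in the datum, and the law of $\xi$ is fixed. Such maps preserve convergence in law \cite{JM}.

Hence $(\xi,\hat w_\eps)$ converges in law to a pair $(\xi,w)$ with $w(t)=S_{s,t}w(s)$. Stationarity and the independence of the future noise pass to the limit. Also $\hat u_\eps\to u=\Phi+w$ in law when tested against test functions.

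\smallskip\noindent\emph{Uniqueness.} Take any stationary solution, and let $g$ be as in (i). By Birkhoff's theorem, the forward and backward time averages of $g$ converge almost surely to the same shift-invariant variable $\bar g$. So $\bar g$ is $\mathcal F_0$-measurable.

Apply Lemma \ref{lem:ac} with $v'=w(0)$, $\eta=\bar g$ and a deterministic $v$. It shows that the time averages of $g$ along the solution started from $v$ converge to $\bar g$ almost surely. That solution is a function of the noise alone. So $\bar g$ is an invariant function of the noise, and is therefore constant. The constant is determined by the law of the solution started from $v$, and it equals $\E g(u)$. This proves (i). It also shows that the whole sequence $\hat u_\eps$ converges in law.

\smallskip\noindent\emph{Proof of (ii).} Write the equation for $\hat u_\eps(t,h)$ forwards and backwards in time, and subtract. By reversibility the drifts cancel, as in \cite{LZ}. So $\hat u_\eps(t,h)-\hat u_\eps(s,h)$ is half the difference of two centred Gaussian variables, each of variance at most $|t-s|\norm h_{L^2}^2$. Hence
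\begin{equation}\label{eq:LZ}
\E|\hat u_\eps(t,h)-\hat u_\eps(s,h)|^4\le3|t-s|^2\norm h_{L^2}^4 .
\end{equation}
Together with the convergence of time averages against test functions, this gives convergence in law of the processes $\hat u_\eps(\cdot,h)$ in $C(\R)$. The convergence is joint for finitely many $h$. Reversibility passes to the limit, and (ii) follows.

\smallskip\noindent\emph{Proof of (iii).} The measure $\nu^r_\eps\propto e^{ru(h)}\nu_\eps$ is reversible for the equation with the additional term $P_\eps f$, where $f=rh/2$. By Remark \ref{rem:force}, Lemma \ref{lem:tight} holds for this equation with $\cN_*$ replaced by $\cN_*+C_h|r|^{1/n}$. The bound \eqref{eq:LZ} is unchanged.

Compare $\hat u_\eps(0,h)$ with a smooth time average, and use the tightness of $\Phi_\eps$ against a fixed test function. For fixed $r$ and all small $\eps$ we obtain
\[
\nu_\eps^r\big(|u(h)|\le C_h(1+|r|^{1/n})\big)\ge\tfrac12 .
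\]
This says that $\int e^{ru(h)}d\nu_\eps\le2\exp(C_h|r|(1+|r|^{1/n}))$. Fatou's lemma gives the bound for $\nu$.

Suppose finally that $u(h)$ is constant under $\nu$. By Lemma \ref{lem:ac}, the solutions started from $v=h$ and from $v=0$ then have the same pairing with $h$ at all positive times. That is, $\langle S_{0,t}h-S_{0,t}0,h\rangle=0$ for $t>0$. Letting $t\downarrow0$ gives $h=0$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:scale}]
We have $(1+\tau L)^{-m}=\frac1{(m-1)!}\int_0^\infty s^{m-1}e^{-s}P_{\tau s}\,ds$. For $m>d_s/2$, \eqref{eq:hk} bounds its kernel by $C\tau^{-d_s/2}(1+d(x,y)/\tau^{1/d_w})^{-A}$. The kernel of $(1-\tau^2\partial_t^2)^{-m}$, and $\tau$ times its derivative, are $\lesssim\tau^{-1}e^{-|t|/2\tau}$. Take $N_0>d_s/2$. We use the identities
\[
\tau L(1+\tau L)^{-1}=1-(1+\tau L)^{-1},\qquad(1+\sigma L)(1+\tau L)^{-1}=\frac\sigma\tau+\Big(1-\frac\sigma\tau\Big)(1+\tau L)^{-1},
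\]
and the analogue of the second one in time. They show that $Q_\sigma^{-N}Q_\tau^{N'}$ is a convex combination of products of resolvent powers, with exponents between $N_0$ and $N'$. The weight of $Q_\tau^{N'}$ in it is at least $1-2N\sigma/\tau$. This proves \eqref{eq:bump}.

For the consequences, insert \eqref{eq:bump} into \eqref{eq:rep} at scale $\sigma$, or into the local form. Then use $\varrho_\tau(\mathbf z)\le\varrho_\sigma(\mathbf z')\prod_j\varrho_\tau(z_j,z'_j)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:X}]
The formula for $C_\eps$ and \eqref{eq:hk} give
\[
\E X_\eps(t,x)^2\lesssim\eps^{-2\beta},\qquad\E|X_\eps(t,x)-X_\eps(t',x)|^2\lesssim\eps^{-2\beta}|t-t'|/\eps .
\]
Apply Kolmogorov's criterion to $X_{\eps/2}$, with values in $L^q(\mu)$, on each of $O(1/\eps)$ intervals of length $\eps$. We have $X_\eps=P_{\eps/4}X_{\eps/2}$, and $P_{\eps/4}$ maps $L^q$ to $C(M)$ with norm $\lesssim\eps^{-d_s/2q}$. So $X_\eps$ is continuous, and $\norm{X_\eps}_{L^\infty(I\times M)}$ has $L^q(\mathbb P)$ norm $\lesssim\eps^{-\beta-D/q}$. Take $q$ large and sum over dyadic $\eps$.
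\end{proof}

\end{document}
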